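# The Szlenk index is a Lipschitz invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Szlenk index and the weak\*-dentability index do not increase under Lipschitz quotient maps between Banach spaces. Consequently, two separable $C(K)$ spaces are Lipschitz equivalent if and only if they are linearly isomorphic. For arbitrary infinite ordinals, $C([0,\beta])$ is a Lipschitz quotient of $C([0,\alpha])$ if and only if $\beta<\alpha^\omega$. The method also shows that every Lipschitz quotient of $c_0$ is a linear quotient of $c_0$, and that every uniform quotient of $\ell_p$, $2<p<\infty$, is a linear quotient of $\ell_p$.

## 1. Introduction

Banach spaces are real and balls are closed. A map $f:X\to Y$ is a *Lipschitz quotient map* with constants $L,c>0$ if it is $L$-Lipschitz and
$$f(B(x,r))\supseteq B(f(x),cr)\qquad(x\in X,\ r>0).$$
Bi-Lipschitz bijections and bounded linear surjections are examples. The map $f$ is a *uniform quotient map* if it is uniformly continuous and for every $r>0$ there is $\delta>0$ with $f(B(x,r))\supseteq B(f(x),\delta)$ for all $x$. We call $Y$ a *linear quotient* of $X$ if there is a bounded linear surjection $X\to Y$.

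### Previous results

By theorems of Bessaga–Pełczyński, Milutin and Samuel, the Szlenk index $Sz$ is a complete isomorphic invariant of the separable infinite-dimensional $C(K)$ spaces (see [Ro]). Brooker [Br] extended Samuel's computation to all ordinals:
$$Sz(C([0,\alpha]))=\omega^{\gamma+1}\quad\text{if}\quad \omega^{\omega^\gamma}\le\alpha<\omega^{\omega^{\gamma+1}}. \tag{1}$$

It is a long-standing problem whether the Szlenk index is determined by the Lipschitz structure of a space. The best previous results we know of are the following.

* A $C(K)$ space uniformly homeomorphic to $c_0$ is isomorphic to $c_0$ (Johnson, Lindenstrauss and Schechtman [JLS]).
* The condition $Sz(X)\le\omega$ is preserved by uniform homeomorphisms (Godefroy, Kalton and Lancien [GKL2]).
* There is a function $\psi:\omega_1\to\omega_1$ such that $Sz(Y)\le\psi(Sz(X))$ whenever $Y$ is a Lipschitz quotient of $X$ and $Sz(X)$ is countable (Dutrieux [D1]).

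The Lipschitz invariance of $Sz$ and the Lipschitz classification of separable $C(K)$ spaces are Problems 19 and 20 in the book of Baudier and Lancien [BL]. Even the case of order-preserving maps between $C(K)$ spaces is posed as Question 5.3 in [CHRS].

### New results

We solve both problems. Write $Dz$ for the weak\*-dentability index.

**Theorem A.** *If a Banach space $Y$ is a Lipschitz quotient of a Banach space $X$, then $Sz(Y)\le Sz(X)$ and $Dz(Y)\le Dz(X)$. In particular, both indices are invariant under Lipschitz equivalence.*

**Theorem B.**

1. *Let $K_1,K_2$ be compact metrizable spaces. Then $C(K_1)$ and $C(K_2)$ are Lipschitz equivalent if and only if they are linearly isomorphic.*
2. *Let $\alpha,\beta$ be arbitrary infinite ordinals. Then $C([0,\beta])$ is a Lipschitz quotient of $C([0,\alpha])$ if and only if $\beta<\alpha^\omega$.*

The condition $\beta<\alpha^\omega$ is the Bessaga–Pełczyński criterion for isomorphism when $\alpha\le\beta<\omega_1$. As a criterion for isomorphism it fails for uncountable ordinals, but by part 2 it describes Lipschitz quotients for all ordinals.

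The method also determines the nonlinear quotients of classical sequence spaces.

**Theorem C.** *Every Lipschitz quotient of $c_0$ is a linear quotient of $c_0$.*

This conclusion was known for spaces that are Lipschitz *equivalent* to a quotient of $c_0$ and whose dual has the approximation property [D2].

**Theorem D.** *For $2<p<\infty$, every uniform quotient of $\ell_p$ is a linear quotient of $\ell_p$.*

Bates, Johnson, Lindenstrauss, Preiss and Schechtman [BJLPS] proved this for $p=2$ and asked about the other $p\in(1,\infty)$. Lima and Randrianarivony [LR] settled $1<p<2$. Theorem D completes the answer.

Theorem A fails for uniform homeomorphisms: Ribe [Ri] found a separable reflexive space uniformly homeomorphic to a space containing $\ell_1$. We do not settle the uniform classification of $C(K)$ spaces.

### Method

We attach to $f$ a set-valued adjoint $\Phi$, which sends subsets of $Y^*$ to weak\* compact convex subsets of $X^*$. We show that $\Phi$ respects a single step of the convex Szlenk derivation on *every* weak\* compact set. The step can then be iterated transfinitely with no accumulation of errors.

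The map $\Phi$ refines the norm $y^*\mapsto\operatorname{Lip}(y^*\circ f)$ used in [GKL1]. Lemma 1 is a form of the classical argument that a Lipschitz function is almost affine near the middle of a segment of almost maximal slope (compare [BJLPS]). The main new step is Lemma 2. Its separation argument is in the spirit of the Clarke–Ledyaev mean value inequality.

## 2. Proof of Theorem A

### 2.1. The indices

Let $A\subseteq X^*$ be weak\* compact and let $\varepsilon>0$.

* $s_\varepsilon A$ is obtained from $A$ by removing all relatively weak\* open subsets of diameter at most $\varepsilon$.
* $d_\varepsilon A$ is obtained by removing all slices $\{x^*\in A:x^*(e)>t\}$, with $e\in X$, of diameter at most $\varepsilon$.
* $k_\varepsilon A$ is the weak\* closed convex hull of $s_\varepsilon A$.

Iterate each operation starting from $B_{X^*}$, taking intersections at limit ordinals. The first ordinals at which the result is empty are denoted $Sz(X,\varepsilon)$, $Dz(X,\varepsilon)$ and $Cz(X,\varepsilon)$ respectively, with value $\infty$ if there is no such ordinal. Their suprema over $\varepsilon>0$ are $Sz(X)$, $Dz(X)$ and $Cz(X)$. Clearly $Sz\le Cz$ and $Sz\le Dz$.

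We use the following known facts.

* **(F1)** $Sz(X)<\infty$ if and only if $X$ is Asplund, that is, every continuous convex function on $X$ is Fréchet differentiable on a dense set. In that case $Sz(X)=\omega^\xi$ for some ordinal $\xi$ (see [Br, §1]).
* **(F2)** If $X$ is separable, then $Cz(X)=Sz(X)$ (Lancien, Procházka and Raja [LPR]).
* **(F3)** If $Sz(X)\le\omega^\xi$, then $Dz(X)\le\omega^{1+\xi}$ (Causey [Ca], extending a theorem of Hájek and Schlumprecht).
* **(F4)** If $\alpha<\omega_1$ and $Sz(Y)>\alpha$, then $Sz(Y_0)>\alpha$ for some separable closed subspace $Y_0$ of $Y$ (Lancien [La]).

### 2.2. A set-valued adjoint

Until §2.4 we assume only that $f:X\to Y$ is $L$-Lipschitz and
$$\sup_{\|h\|\le r}y^*\big(f(x+h)-f(x)\big)\ge cr\|y^*\|\qquad(x\in X,\ r>0,\ y^*\in Y^*). \tag{2}$$
A Lipschitz quotient map with constants $L,c$ satisfies (2).

For a nonempty set $A\subseteq B_{Y^*}$, define
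$$p_A(u)=\sup\left\{\frac{y^*(f(x+tu)-f(x))}{t}:\ y^*\in A,\ x\in X,\ t>0\right\}\qquad(u\in X).$$
This function is positively homogeneous, and $|p_A(u)|\le L\|u\|$. Splitting the increment from $x$ to $x+t(u+v)$ at $x+tu$ shows that it is subadditive. Put
$$\Phi(A)=\{x^*\in X^*:x^*\le p_A\},\qquad \Phi(\emptyset)=\emptyset .$$

By the Hahn–Banach theorem, for $A\neq\emptyset$ the set $\Phi(A)$ is a nonempty weak\* compact convex subset of $LB_{X^*}$, and $p_A(u)=\max_{x^*\in\Phi(A)}x^*(u)$. The map $\Phi$ is monotone. Also, $\Phi(A)$ does not change when $A$ is replaced by its weak\* closed convex hull.

If $p_A$ has Fréchet derivative $x^*$ at a point $e$, then sublinearity gives $x^*\in\Phi(A)$ and $x^*(e)=p_A(e)$.

**Lemma 1.** *Let $e\in X$, $x^*\in X^*$ and $a,\rho>0$ satisfy*
$$p_A(e+v)\le p_A(e)+x^*(v)+a\qquad(\|v\|\le\rho). \tag{3}$$
*Suppose that $y^*\in A$, $x\in X$ and $t>0$ satisfy*
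$$y^*\big(f(x+te)-f(x-te)\big)>2t\,(p_A(e)-a). \tag{4}$$
*Then $y^*\circ f-x^*$ has oscillation at most $4ta$ on $B(x,t\rho)$.*

*Proof.* Put $g=y^*\circ f$. For $\|v\|\le\rho$, the definition of $p_A$ and (3) give
$$g(x+tv)-g(x-te)\le t\,(p_A(e)+x^*(v)+a),$$
$$g(x+te)-g(x+tv)\le t\,(p_A(e)-x^*(v)+a).$$
Subtract the second inequality from (4). Together with the first, this gives
$$t\,(p_A(e)-3a)\le g(x+tv)-x^*(tv)-g(x-te)\le t\,(p_A(e)+a).\qquad\square$$

**Lemma 2.** *Let $A\subseteq B_{Y^*}$ be nonempty, and suppose that $p_A$ has Fréchet derivative $x^*$ at some point. Let $V$ be a weak\* neighbourhood of $x^*$, and let $\eta>0$. Then there are $y^*\in A$ and a relative weak\* neighbourhood $W$ of $y^*$ in $B_{Y^*}$ such that, for each $z^*\in W$, some $w^*\in\Phi(\{z^*\})\cap V$ satisfies*
$$\|w^*-x^*\|\ge c\|z^*-y^*\|-\eta .$$

*Proof.* Choose a finite-dimensional subspace $F\subseteq X$ and $M\ge1$ so that $V$ contains every $w^*$ with
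$$\|(w^*-x^*)|_F\|\le(2L+\eta)/M.$$

Let $e$ be the point of differentiability. For small $\rho$, (3) holds with $a=\eta\rho/(12M)$. By the definition of $p_A(e)$, there are $y^*\in A$, $x$ and $t$ satisfying (4). Put $r=t\rho/M$. By Lemma 1,
$$y^*\circ f-x^*\ \text{ has oscillation at most }\eta r/3\text{ on }B(x,Mr). \tag{5}$$

Let $W$ consist of those $z^*\in B_{Y^*}$ for which
$$\big|(z^*-y^*)\big(f(x+u)-f(x)\big)\big|\le\eta r/3\qquad(u\in MrB_F). \tag{6}$$
The set $f(x+MrB_F)$ is norm compact, so $W$ is a relative weak\* neighbourhood of $y^*$.

Fix $z^*\in W$ and put $b=c\|z^*-y^*\|-\eta$. By (2), there is $h$ with $\|h\|\le r$ and
$$(z^*-y^*)\big(f(x+h)-f(x)\big)\ge cr\|z^*-y^*\|-\eta r/3. \tag{7}$$
Combining (5), (6) and (7), for every $u\in MrB_F$ we obtain
$$p_{\{z^*\}}(h-u)\ge z^*\big(f(x+h)-f(x+u)\big)\ge x^*(h-u)+rb .$$

Thus the sublinear function $p_{\{z^*\}}-x^*$ is at least $rb$ on the convex set $h-MrB_F$. The Mazur–Orlicz form of the Hahn–Banach theorem says that a sublinear function has a linear minorant with the same infimum on any given nonempty convex set. Hence there is a linear $\ell\le p_{\{z^*\}}-x^*$ such that
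$$\ell(h)-Mr\|\ell|_F\|\ge rb. \tag{8}$$

Put $w^*=x^*+\ell$. Then $w^*\in\Phi(\{z^*\})$ and $\|\ell\|\le2L$. Since $\|h\|\le r$, (8) gives $\|\ell\|\ge b$. It also gives $M\|\ell|_F\|\le2L-b\le2L+\eta$, so $w^*\in V$. $\square$

### 2.3. Transferring the derivations

**Proposition 3.** *Let $X$ be Asplund. For every weak\* compact $A\subseteq B_{Y^*}$ and every $\varepsilon>0$,*
$$\Phi(k_\varepsilon A)\subseteq k_{c\varepsilon/3}\,\Phi(A),\qquad \Phi(d_\varepsilon A)\subseteq d_{c\varepsilon/4}\,\Phi(A).$$

*Proof.* For the first inclusion, put $A'=s_\varepsilon A$ and $\delta=c\varepsilon/3$. We may assume $A'\ne\emptyset$.

Suppose $p_{A'}$ has Fréchet derivative $x^*$ at $e$. Then $x^*\in\Phi(A')\subseteq\Phi(A)$. Given a weak\* neighbourhood $V$ of $x^*$, apply Lemma 2 to $A'$ with $\eta=c\varepsilon/6$, obtaining $y^*\in A'$ and $W$. Since $y^*\in s_\varepsilon A$, there is $z^*\in W\cap A$ with $\|z^*-y^*\|>\varepsilon/2$. The lemma gives $w^*\in\Phi(A)\cap V$ with $\|w^*-x^*\|>\delta$.

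As $V$ was arbitrary, $x^*\in s_\delta\Phi(A)$. Since $p_{A'}(e)=x^*(e)$, it follows that
$$p_{A'}(e)\le\sup\{w^*(e):w^*\in s_\delta\Phi(A)\}.$$
Because $X$ is Asplund, this holds for a dense set of $e$, and by continuity for all $e$. By separation, $\Phi(k_\varepsilon A)=\Phi(A')\subseteq k_\delta\Phi(A)$.

For the second inclusion, put $\delta=c\varepsilon/4$. Let
$$S=\{w^*\in\Phi(A):w^*(e)>p_A(e)-a\},\qquad a>0,$$
be a slice of diameter at most $\delta$. We must show that $\Phi(d_\varepsilon A)$ misses $S$, and we may assume $d_\varepsilon A\neq\emptyset$.

Choose $x^*\in\Phi(A)$ with $x^*(e)=p_A(e)$. Let $w^*\in\Phi(A)$ and put $b=p_A(e)-w^*(e)$. Considering the part of the segment $[x^*,w^*]$ that lies in $S$, we get $\|w^*-x^*\|\le\delta\max(1,b/a)$. So for $\|v\|\le\rho:=a/\delta$,
$$w^*(e+v)\le p_A(e)-b+x^*(v)+\max(a,b)\le p_A(e)+x^*(v)+a.$$
Thus (3) holds.

Fix $x$ and $t$, and let $y_1^*,y_2^*\in A$ both satisfy (4). The oscillation of $(y_1^*-y_2^*)\circ f$ on $B(x,t\rho)$ is at most $8ta$ by Lemma 1. It is at least $2ct\rho\|y_1^*-y_2^*\|$ by (2). Hence $\|y_1^*-y_2^*\|\le4\delta/c=\varepsilon$.

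So (4) defines a slice of $A$ of diameter at most $\varepsilon$, and this slice misses $d_\varepsilon A$. Since $x$ and $t$ were arbitrary, $p_{d_\varepsilon A}(e)\le p_A(e)-a$, as required. $\square$

**Corollary 4.** *For every $\varepsilon>0$,*
$$Cz(Y,\varepsilon)\le Cz\Big(X,\frac{c\varepsilon}{3L}\Big),\qquad Dz(Y,\varepsilon)\le Dz\Big(X,\frac{c\varepsilon}{4L}\Big),$$
*provided $X$ is Asplund.*

*Proof.* By transfinite induction,
$$\Phi(k_\varepsilon^\alpha B_{Y^*})\subseteq k_{c\varepsilon/3}^\alpha(LB_{X^*})=L\,k^\alpha_{c\varepsilon/(3L)}B_{X^*}.$$
The successor step uses Proposition 3 and the monotonicity of the derivation. The limit step uses the monotonicity of $\Phi$. Since $\Phi$ sends nonempty sets to nonempty sets, the first inequality follows. The second is proved in the same way. $\square$

### 2.4. Conclusion of the proof

Let $f$ be a Lipschitz quotient map. By (F1), we may assume that $X$ is Asplund and $Sz(X)=\omega^\xi$. Corollary 4 gives $Dz(Y)\le Dz(X)$. If $X$ is separable, Corollary 4 and (F2) give
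$$Sz(Y)\le Cz(Y)\le Cz(X)=Sz(X).$$

Now let $X$ be arbitrary. If $\xi\ge\omega$, then (F3) gives
$$Sz(Y)\le Dz(Y)\le Dz(X)\le\omega^{1+\xi}=Sz(X).$$

Finally, let $\xi<\omega$ and suppose that $Sz(Y)>Sz(X)$. By (F4), there is a separable $Y_0\subseteq Y$ with $Sz(Y_0)>Sz(X)$. Closing off in countably many steps, we find countable $\mathbb Q$-linear subspaces $D\subseteq X$ and $E\subseteq Y$ such that:

* $Y_0\subseteq\overline E$ and $f(D)\subseteq E$;
* for all $x\in D$ and $y\in E$, there is $h\in D$ with $\|h\|\le\|y\|/c$ and $f(x+h)=f(x)+y$.

By continuity, the restriction $f:\overline D\to\overline E$ satisfies (2). Corollary 4 and (F2) now give
$$Sz(Y_0)\le Sz(\overline E)\le Sz(\overline D)\le Sz(X),$$
a contradiction. This proves Theorem A. $\square$

## 3. Proof of Theorem B

**Part 1.** Suppose $C(K_1)$ and $C(K_2)$ are Lipschitz equivalent. If one is finite-dimensional, they have the same dimension. Otherwise, each $C(K_i)$ is isomorphic either to $C([0,1])$, of Szlenk index $\infty$, or to $C([0,\omega^{\omega^\gamma}])$ for some $\gamma<\omega_1$, of Szlenk index $\omega^{\gamma+1}$ (see [Ro]). Their Szlenk indices agree by Theorem A, so they are isomorphic. The converse is trivial.

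**Part 2.** Choose $\lambda=\omega^{\omega^\gamma}$ with $\lambda\le\alpha<\lambda^\omega$. Then $\alpha^\omega=\lambda^\omega$. The necessity of $\beta<\alpha^\omega$ follows from Theorem A and (1).

Conversely, let $\beta<\lambda^n$ with $2\le n<\omega$. Write $C_0([0,\mu])$ for the continuous functions vanishing at $\mu$, and put $E=C_0([0,\lambda])$. By [Br, Lemma 2.3], $C_0([0,\lambda^n])$ is isomorphic to $c_0(\lambda,E)$. Restriction maps $C_0([0,\lambda^n])$ onto $C([0,\beta])$, and $C([0,\alpha])$ onto $C([0,\lambda])$. It therefore suffices to show that $c_0(\lambda,E)$ is a Lipschitz quotient of $C([0,\lambda])$.

*A linear quotient.* Let $Z=\big(\bigoplus_{\xi<\lambda}C([0,\xi])\big)_{c_0}$ and $\sigma_\xi=\sum_{\zeta<\xi}(1+\zeta+1)$. The ordinals below $\lambda$ are closed under sums and products, so the disjoint intervals $[\sigma_\xi,\sigma_\xi+1+\xi]$ lie in $[0,\lambda)$. For $g\in C([0,\lambda])$, set
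$$(Rg)_\xi(\tau)=g(\sigma_\xi+1+\tau)-g(\sigma_\xi)\qquad(\tau\le\xi).$$
Every increasing sequence of these intervals converges to a point. Hence the oscillations of $g$ on them form a null family, and $Rg\in Z$. The bounded operator $R$ is onto: copy the coordinates of an element of $Z$ onto the clopen intervals $(\sigma_\xi,\sigma_\xi+1+\xi]$, and use the value zero elsewhere.

*The supremum map.* Regard each $C([0,\xi])$ as a subspace of $E$, extending functions by zero. For a cofinal set $S\subseteq\lambda$ and $w\in Z$, define pointwise
$$M_S(w)=\sup_{\xi\in S}w_\xi .$$
Since $S$ is infinite and $w$ is a null family, this is a uniform limit of finite maxima of the positive parts $w_\xi^+$. So $0\le M_S(w)\in E$, and $M_S$ is $1$-Lipschitz.

*Claim. If $w\in Z$ and $0\le h\in E$, there is $w'\in Z$, equal to $w$ outside $S$, with $\|w'-w\|\le3\|h\|$ and $M_S(w')=M_S(w)+h$.*

Assume $r=\|h\|>0$. Put $m=M_S(w)$ and $k=\min(m+h,2r)\in E$. The set $F=\{\xi\in S:\|w_\xi\|>r\}$ is finite. Choose $\xi_1<\xi_2<\cdots$ in $S\setminus F$ with $k\le1/j$ on $(\xi_j,\lambda]$. Let $I_1=[0,\xi_1]$ and $I_j=(\xi_{j-1},\xi_j]$ for $j>1$. Define
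$$w'_\xi=w_\xi+h1_{[0,\xi]}\quad(\xi\in F),\qquad w'_{\xi_j}=k1_{I_j},$$
and leave the other coordinates unchanged.

Then $w'\in Z$, $\|w'-w\|\le3r$, and $0\le M_S(w')\le m+h$. If $m(\tau)>r$, the supremum $m(\tau)$ is attained at some $\xi\in F$ with $\xi\ge\tau$, and $w'_\xi(\tau)=m(\tau)+h(\tau)$. If $m(\tau)\le r$, then $m(\tau)+h(\tau)=k(\tau)$, and this value is either zero or equal to some $w'_{\xi_j}(\tau)$. This proves the claim.

Every tail of $\lambda$ has cardinality $|\lambda|$. A recursion of length $|\lambda|$ therefore gives pairwise disjoint cofinal sets $S_i,S_i'$, for $i<\lambda$. Define
$$Q:Z\to c_0(\lambda,E),\qquad Q(w)=\big(M_{S_i}(w)-M_{S_i'}(w)\big)_{i<\lambda}.$$
This map is $2$-Lipschitz. Given $w\in Z$ and $h=(h_i)\in c_0(\lambda,E)$, apply the claim with $h_i^+$ on $S_i$ and with $h_i^-$ on $S_i'$. Since $(\|h_i\|)$ is a null family, this produces $w'\in Z$ with $Q(w')=Q(w)+h$ and $\|w'-w\|\le3\|h\|$. Thus $Q\circ R$ is a Lipschitz quotient map. $\square$

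## 4. Proof of Theorem C

We use two further known results.

* **(F5)** [GKL1] A separable space $Y$ embeds isomorphically into $c_0$ if it has an equivalent norm whose dual norm satisfies, for some $\kappa>0$,
$$\limsup|y_n^*|\ge|y^*|+\kappa\limsup|y_n^*-y^*|\quad\text{whenever }y_n^*\to y^*\text{ weak*}.$$
* **(F6)** [LP] Every countable family of real Lipschitz functions on $c_0$ has a common point of Fréchet differentiability.

Let $f:c_0\to Y$ be a Lipschitz quotient map. Then $Y$ is separable.

### Step 1: $Y$ embeds into $c_0$

Put $|y^*|=\operatorname{Lip}(y^*\circ f)$. By (2), $c\|y^*\|\le|y^*|\le L\|y^*\|$. This norm is weak\* lower semicontinuous, so it is dual to an equivalent norm on $Y$. For $y^*\in B_{Y^*}$,
$$|y^*|=\sup_{\|u\|\le1}p_{\{y^*\}}(u)=\sup\{\|w^*\|:w^*\in\Phi(\{y^*\})\}.$$

Let $y_n^*\to y^*$ weak\*. By scaling, assume these functionals all lie in $B_{Y^*}$. Given $\eta>0$, choose a point $e\in B_{c_0}$ of Fréchet differentiability of $p_{\{y^*\}}$ with $p_{\{y^*\}}(e)>|y^*|-\eta$. The derivative $x^*\in\ell_1$ then has $\|x^*\|>|y^*|-\eta$.

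In $\ell_1$, the point $x^*$ has a weak\* neighbourhood $V$ on which $\|w^*\|\ge\|x^*\|+\|w^*-x^*\|-\eta$. Lemma 2 with $A=\{y^*\}$ gives, for large $n$,
$$|y_n^*|\ge|y^*|+c\|y_n^*-y^*\|-3\eta .$$
So (F5) applies with $\kappa=c/L$.

After changing $L$ and $c$, we may assume that $Y$ is a subspace of $c_0$. Let $P_m$ denote the projection onto the first $m$ coordinates, in $c_0$ or in $\ell_1$, and put $Y_m=Y\cap\ker P_m$.

### Step 2: local linear quotients

**Lemma 5.** *Let $C=2/c$. For all $m\in\mathbb N$ and $\eta>0$ there is $m'$ with the following property. For every compact $G\subseteq B_{Y_{m'}}$, there are $N$ and a linear operator $S:\ell_\infty^N\to Y$ with*
$$\|S\|\le L,\qquad\|P_mS\|\le\eta,\qquad G\subseteq S(CB_{\ell_\infty^N})+\eta B_Y .$$

*Proof.* Apply (F6) to the functions $y^*\circ f$, with $y^*$ in a countable dense subset of $Y^*$. Since $\operatorname{Lip}(y^*\circ f)\le L\|y^*\|$, every $y^*\circ f$ is Fréchet differentiable at the resulting point. Translating, assume that this point is $0$ and that $f(0)=0$. Let $Ty^*\in\ell_1$ be the derivative there. The map $T$ is linear, and (2) gives
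$$c\|y^*\|\le\|Ty^*\|\le L\|y^*\|.$$

Let $\varphi_1,\dots,\varphi_m\in Y^*$ be the first $m$ coordinate functionals. Choose $n$ so that $R=(I-P_n)T$ satisfies $\|R\varphi_i\|<\eta$ for all $i\le m$. We claim that for some $m'$,
$$y^*(y)\le C\|Ry^*\|+\tfrac\eta3\|y^*\|\qquad(y\in B_{Y_{m'}},\ y^*\in Y^*). \tag{9}$$

Otherwise, there are $y_k\in B_{Y_k}$ and unit functionals $y_k^*$ with $y_k^*(y_k)>C\|Ry_k^*\|+\eta/3$. Pass to a subsequence along which $P_nTy_k^*$ converges and $\|Ry_k^*\|$ tends to a limit $a$. The lower bound on $T$ gives
$$\limsup_j\limsup_k\|y_k^*-y_j^*\|\le2a/c=Ca.$$
Since $(y_k)$ is weakly null, it follows that $\limsup_k y_k^*(y_k)\le Ca$. This contradiction proves (9).

Call an operator $S:\ell_\infty^N\to Y$ *admissible* if $\|S\|\le L$ and $\|P_mS\|\le\eta$. Identify $\ell_\infty^N$ with the span $E_N$ of the coordinates $n+1,\dots,n+N$ in $c_0$. Fix a smooth compactly supported probability density $\psi$ on $E_N$. For $r>0$, the map $u\mapsto\int f(u+rv)\psi(v)\,dv$ is smooth and $L$-Lipschitz on $E_N$. Its derivative at $0$ is
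$$S_{N,r}u=-\int\frac{f(rv)}r\,\partial_u\psi(v)\,dv ,$$
and $\|S_{N,r}\|\le L$. Letting $r\to0$ and integrating by parts, we get $S_{N,r}^*y^*\to(Ty^*)|_{E_N}$ for every $y^*$. Consequently $S_{N,r}$ is admissible for small $r$, and
$$\lim_{N\to\infty}\lim_{r\to0}\|S_{N,r}^*y^*\|=\|Ry^*\|. \tag{10}$$

Let $y_1,\dots,y_l\in G$ be an $\eta/3$-net of $G$. In $Y^l$ with the maximum norm, consider
$$\mathcal C=\{(Su_1,\dots,Su_l):S\text{ admissible},\ \|u_i\|\le C\}.$$
This set is convex: if $S,S'$ are admissible and $0\le t\le1$, then $(u,u')\mapsto tSu+(1-t)S'u'$ is admissible. By (9) and (10), whenever $\sum_i\|y_i^*\|=1$,
$$\sum_iy_i^*(y_i)\le\sup_{(z_i)\in\mathcal C}\sum_iy_i^*(z_i)+\frac\eta3 .$$
By Hahn–Banach, $(y_1,\dots,y_l)$ has distance at most $\eta/3$ from $\mathcal C$. Any point of $\mathcal C$ within $\eta/2$ of it supplies the required $S$. $\square$

### Step 3: assembling a surjection

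We finish with a blocking argument in the style of Johnson and Zippin. Since $P_mY$ is finite-dimensional, for each $m$ there is a polytope $Q_m\subseteq2B_Y$ with $P_mQ_m\supseteq P_mB_Y$. Put $\eta_k=2^{-k-3}$.

We construct strictly increasing sequences $(\mu_k)$ and $(m_k)$, and operators $S_k:\ell_\infty^{N_k}\to Y$. Start with $\mu_1=1$ and $\mu_2=2$. Once $\mu_k$ is chosen, take for $m_k$ a sufficiently large $m'$ given by Lemma 5 for $(\mu_k,\eta_k)$. Once $m_k$ and $m_{k+1}$ are chosen, let $S_k$ be given by that lemma for the compact set
$$G_k=\tfrac14\big((Q_{m_{k+1}}-Q_{m_k})\cap Y_{m_k}\big).$$
Then choose $\mu_{k+2}>\mu_{k+1}$ with $\|(I-P_{\mu_{k+2}})S_k\|\le\eta_k$. Finally, choose any $S_0:\ell_\infty^{N_0}\to Y$ that maps the unit ball onto a set containing $Q_{m_1}$.

For $k\ge1$, the operator $S_k$ is within $2\eta_k$ of an operator into $c_0$ whose range is supported on $(\mu_k,\mu_{k+2}]$. No integer lies in more than two of these intervals. Hence $S((a_k))=\sum_{k\ge0}S_ka_k$ defines a bounded operator from $\big(\bigoplus_k\ell_\infty^{N_k}\big)_{c_0}=c_0$ into $Y$.

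Given $y\in B_Y$, choose $u_k\in Q_{m_k}$ with $P_{m_k}u_k=P_{m_k}y$. Then $u_k\to y$ weakly and $u_{k+1}-u_k\in4G_k$. So for every $y^*\in Y^*$,
$$y^*(y)=y^*(u_1)+\sum_{k\ge1}y^*(u_{k+1}-u_k)\le\|S_0^*y^*\|+4C\sum_{k\ge1}\|S_k^*y^*\|+\tfrac12\|y^*\|.$$
Taking the supremum over $y$ gives $\|y^*\|\le2\max(1,4C)\|S^*y^*\|$. Thus $S^*$ is bounded below, and $S$ is onto. $\square$

## 5. Proof of Theorem D

Let $2<p<\infty$ and $q=p/(p-1)$. We use the following known results.

* **(F7)** [BJLPS] Every uniform quotient of $L_p[0,1]$ is a linear quotient of $L_p[0,1]$.
* **(F8)** (Johnson [J]) Let $Z$ be a closed subspace of $L_q[0,1]$, where $1<q<2$. Suppose there is $C$ such that every normalized weakly null sequence in $Z$ has a subsequence $C$-equivalent to the unit vector basis of $\ell_q$. Then $Z$ embeds isomorphically into $\ell_q$.

Let $f:\ell_p\to Y$ be a uniform quotient map. By (F7), $Y$ is reflexive, and after renorming we may assume $Y^*\subseteq L_q[0,1]$. Subdividing segments gives constants $L,c>0$ such that
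$$\|f(x)-f(x')\|\le L\max(1,\|x-x'\|)$$
and (2) holds for all $r\ge1$. For $R\ge1$, put
$$N_R(y^*)=\sup\left\{\frac{y^*(f(x)-f(x'))}{\|x-x'\|}:\|x-x'\|\ge R\right\}.$$
This is nonincreasing in $R$ and at most $L\|y^*\|$. Letting $r\to\infty$ in (2) shows that it is at least $c\|y^*\|$.

The next lemma is a large-scale version of Lemma 2.

**Lemma 6.** *For each $M\ge1$ there is $K\ge1$ with the following property. Suppose $R\ge1$, $\|y^*\|\le M$ and $a:=N_{KR}(y^*)\ge c$. If $(y_n^*)$ is normalized and weakly null, then for infinitely many $n$,*
$$N_R(y^*+y_n^*)^q\ge a^q+(c/2)^q .$$

*Proof.* Put $\sigma=1+(2LM/c)^{q-1}$ and $\theta=c/(8\sigma(LM+1))$. By uniform smoothness of $\ell_p$, there is $\rho\in(0,\frac12]$ such that
$$\|e+v\|\le1+e^*(v)+\theta\rho\qquad(\|e\|=1,\ \|v\|\le\rho),$$
where $e^*$ is the norming functional of $e$. Fix an integer $J>LM/(\theta\rho)$. Put $K=4^J\sigma/\rho$ and $R_j=4^j\sigma R/\rho$.

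The numbers $N_{R_j}(y^*)$, $0\le j\le J$, are nonincreasing and lie in $[a,LM]$. So for some $j\ge1$, writing $b=N_{R_{j-1}}(y^*)\ge a$, we have $N_{R_j}(y^*)>b-\theta\rho$. Put $g=y^*\circ f$. Choose $x$, a unit vector $e$ and $t\ge R_j/2$ with
$$g(x+te)-g(x-te)>2t(b-\theta\rho).$$

For $\|v\|\le\rho$, the point $x+tv$ has distance at least $t/2\ge R_{j-1}$ from both $x\pm te$. Hence
$$g(x+tv)-g(x-te)\le bt(1+e^*(v)+\theta\rho),$$
$$g(x+te)-g(x+tv)\le bt(1-e^*(v)+\theta\rho).$$
Put $r=\rho t/\sigma$, so that $r\ge2R$. As in Lemma 1, the last three displayed inequalities show that the oscillation of $g-be^*$ on $B(x,\sigma r)$ is at most $2(b+1)\theta\rho t\le cr/4$.

By (2), choose $h_n$ with $\|h_n\|\le r$ and $y_n^*(f(x+h_n)-f(x))\ge cr-1/n$. Pass to a subsequence with $h_n\to h$ weakly. Set
$$s=(2a/c)^{q-1}\ge1,\qquad u=h-sre,$$
so that $\|u\|\le\sigma r$. In $\ell_p$ we have
$$\|h_n\|^p=\|h_n-h\|^p+\|h\|^p+o(1),\qquad \|h_n-u\|^p=\|h_n-h\|^p+(sr)^p+o(1).$$
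Thus $\|h_n-u\|\ge R$ for large $n$, and $\limsup\|h_n-u\|\le r(1+s^p)^{1/p}$.

Also $e^*(h_n-u)\to sr$ and $y_n^*(f(x+u)-f(x))\to0$. Therefore
$$\liminf\,(y^*+y_n^*)\big(f(x+h_n)-f(x+u)\big)\ge bsr-\frac{cr}4+cr .$$
Along the subsequence, it follows that
$$\liminf N_R(y^*+y_n^*)\ge\frac{as+3c/4}{(1+s^p)^{1/p}}>\frac{as+c/2}{(1+s^p)^{1/p}}=\big(a^q+(c/2)^q\big)^{1/q}.\qquad\square$$

Let $(z_n)$ be any normalized weakly null sequence in $Y^*$, and let $m\in\mathbb N$. Take $K$ from Lemma 6 with $M=m$. Starting from $N_{K^{m-1}}(z_1)\ge c$, apply the lemma $m-1$ times. This gives $n_1<\dots<n_m$ with
$$\|z_{n_1}+\dots+z_{n_m}\|\ge\frac1L N_1(z_{n_1}+\dots+z_{n_m})\ge\kappa m^{1/q},\qquad\kappa=\frac c{2L}. \tag{11}$$

It remains to deduce the hypothesis of (F8), by a standard argument. The Haar basis of $L_q$ is unconditional. So, by Khintchine's inequality, we may pass to a subsequence for which $\|\sum a_nz_n\|_q$ is within a factor $A=A(q)$ of $\|(\sum a_n^2z_n^2)^{1/2}\|_q$, for all scalars $(a_n)$.

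By the subsequence splitting lemma, we may further assume that $z_n=z_n1_{E_n}+u_n$, where the sets $E_n$ are disjoint and $(|u_n|^q)$ is uniformly integrable. We may also assume that $\|z_n1_{E_n}\|_q$ tends to a limit $\delta$.

Since $q<2$, we have $\|(\sum w_i^2)^{1/2}\|_q\le(\sum\|w_i\|_q^q)^{1/q}$ for any $w_i\in L_q$. Apply (11) to the tails of $(z_n)$, and split each $u_n$ at a height $\tau>0$. This gives
$$\kappa m^{1/q}\le A\Big(\delta m^{1/q}+\tau m^{1/2}+m^{1/q}\sup_n\|u_n1_{\{|u_n|>\tau\}}\|_q\Big).$$
Divide by $m^{1/q}$, let $m\to\infty$, and then let $\tau\to\infty$. We obtain $\delta\ge\kappa/A$.

After discarding finitely many terms, $\|z_n1_{E_n}\|_q\ge\kappa/(2A)$ for all $n$. Since the $E_n$ are disjoint, the square function estimates yield
$$\frac{\kappa}{2A^2}\Big(\sum|a_n|^q\Big)^{1/q}\le\Big\|\sum a_nz_n\Big\|_q\le A\Big(\sum|a_n|^q\Big)^{1/q}.$$
These constants do not depend on the original sequence. By (F8), $Y^*$ embeds into $\ell_q$. Since $Y$ is reflexive, it is a linear quotient of $\ell_p$. $\square$
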